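# Brownian eigenvectors and the exact localization length of Gaussian band matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting law of a bulk eigenvector of the real and the complex Gaussian block band matrix, in the delocalized, critical and localized regimes. The mass profile is the exponential of a Brownian motion with drift, the shape found by Rifkind–Virág and Nakano for one-channel Schrödinger operators. We deduce the Fyodorov–Mirlin formula for the inverse participation ratio. We also prove Dorokhov's law for the smallest Lyapunov exponents, with the exact constant. In particular, the localization length at energy $E$ is asymptotic to $\beta(4-E^2)W^2/3$.

## 1. Introduction

### The model

Let $\mathbb F=\mathbb R$ ($\beta=1$) or $\mathbb F=\mathbb C$ ($\beta=2$). Define an $n\times n$ matrix $s$ by $s_{ij}=\frac13\mathbf 1_{|i-j|\le1}$, except that $s_{11}=s_{nn}=\frac23$. Its rows sum to one. Let $H$ be the Hermitian block tridiagonal matrix of size $N=nW$, with $W\times W$ blocks over $\mathbb F$, whose density is proportional to
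$$\exp\Big(-\frac{\beta W}{4}\sum_{|i-j|\le1}s_{ij}^{-1}|H_{ij}|^2\Big).$$
Here $|\cdot|$ is the Hilbert–Schmidt norm. Write $A_j=H_{jj}$ and $B_j=H_{j,j+1}$. This is the Wegner orbital model with the variance profile of Yau and Yin [YY], on a path. For $|E|<2$ put
$$v=v(E)=\frac{12}{\beta(4-E^2)}.$$

### Previous results

Rifkind and Virág [RV] proved that eigenvectors of the critical one-dimensional Schrödinger operator have the shape $\exp(\mathcal Z_t-|t|/2)$, up to a change of scale, where $\mathcal Z$ is a two-sided Brownian motion. They conjectured that this shape is universal for critical one-dimensional operators. Nakano [N] obtained it, in logarithmic time, for decaying potentials. Dumaz and Labbé [DL] obtained it for white noise. These proofs use Prüfer variables, which are specific to one channel.

For many channels, Fyodorov and Mirlin [FM] predicted the eigenvector statistics by a nonrigorous $\sigma$-model calculation. Dorokhov's theory [Do, Be] predicts that the smallest Lyapunov exponents are proportional to $1,\,1+\beta,\,1+2\beta,\dots$. The best rigorous results I know are the following.

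- Yau–Yin [YY] and Erdős–Riabov [ER] proved delocalization for $W^2\ge N^{1+\epsilon}$.
- Drogin [D1] proved the bound $W^Ce^{-c|x-y|/W^2}$ for eigenfunction correlators of real block band matrices. In [D2] he proved that the Lyapunov gaps of the block Anderson model are at least $c/W$. The constants are not identified.
- Fan and Zou [FZ] proved Poisson statistics for $W^2\log N\ll N$.
- Ghosal and Remy [GR] treated the complex model on a ring, with arbitrary coupling. They proved quantum unique ergodicity when $N/W^2\to0$, and joint convergence of eigenvalues and mass profiles when $N/W^2\to\tau<\infty$. Their limit is encoded by a random entire function built from the DMPK diffusion, and is shown to have nontrivial profile variance.

Dorokhov's law has been derived for weak disorder at fixed width; see [RS, BBD]. An exact spectrum for a continuum model with $\beta=2$ appears in the physics paper [X].

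### New results

Choose an eigenpair $(\lambda,\psi)$ of $H$ uniformly, with $\|\psi\|=1$ and a uniform global sign or phase. Write $\psi=(\psi_1,\dots,\psi_n)$ in blocks. By invariance, the directions $\psi_j/\|\psi_j\|$ are independent and uniform given $\lambda$ and the norms $\|\psi_j\|$. So only the norms need to be described.

Given $\psi$, choose a block $U$ with $\mathbb P(U=u)=\|\psi_u\|^2$, and set
$$Y_W(t)=\log\frac{\|\psi_{U+tW}\|^2}{\|\psi_U\|^2}.$$
We interpolate linearly and extend by constants beyond the ends of the path. Given $E$ and an interval $\mathcal J\ni0$, let
$$Y(t)=\sqrt{v(E)}\,\mathcal Z_t-\tfrac12v(E)|t|,\qquad t\in\mathcal J,\tag{1}$$
also extended by constants. Functions carry the locally uniform topology.

**Theorem 1 (shape).** Let $n,W\to\infty$ with $n/W=N/W^2\to\tau\in(0,\infty]$. Then
$$\big(\lambda,\ U/n,\ Y_W,\ W\|\psi_U\|^2\big)\ \Rightarrow\ \Big(\mathsf E,\ \mathsf U,\ Y,\ \big(\textstyle\int_{\mathcal J}e^{Y}\big)^{-1}\Big).$$
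Here $\mathsf E$ is semicircular on $[-2,2]$, $\mathsf U$ is uniform on $[0,1]$, and $\mathsf E,\mathsf U,\mathcal Z$ are independent. The process $Y$ is (1) with $E=\mathsf E$ and $\mathcal J=[-\tau\mathsf U,\tau(1-\mathsf U)]$, which is $\mathbb R$ if $\tau=\infty$.

If instead $n/W\to0$, then $\max_j\big|n\|\psi_j\|^2-1\big|\to0$ in probability.

Let $\mathbb P_E$ be the law given $\lambda=E$, and $\mathbb P_{E,u}$ the law given $\lambda=E$ and $U=u$. Section 2 gives explicit versions for every $E$.

**Theorem 2 (fixed energy).** Let $n,W\to\infty$. The following hold uniformly for $E$ in compact subsets of $(-2,2)$.

(a) Suppose $u/W\to\tau_-$ and $(n-u)/W\to\tau_+$, where $\tau_\pm\in[0,\infty]$ are not both zero. Then under $\mathbb P_{E,u}$,
$$(Y_W,W\|\psi_u\|^2)\Rightarrow\big(Y,(\textstyle\int_{\mathcal J}e^Y)^{-1}\big),\qquad \mathcal J=[-\tau_-,\tau_+].$$

(b) For each $q\in\mathbb R$, uniformly in $n,u,j$,
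$$\log\mathbb E_{E,u}\Big(\frac{\|\psi_j\|}{\|\psi_u\|}\Big)^{2q}=\Big(\frac{v\,q(q-1)}2+o(1)\Big)\frac{|j-u|}W+o(1).$$

(c) With no relation assumed between $n$ and $W$,
$$\mathbb E_E\sum_{x=1}^N|\psi(x)|^4=(1+o(1))\Big(1+\frac2\beta\Big)\Big(\frac1N+\frac{2}{\beta(4-E^2)W^2}\Big).$$

Part (c) is the Fyodorov–Mirlin formula. Part (b) with $q=\frac12$ gives the exact decay rate of the normalized block eigenfunction correlator, with no polynomial prefactor.

Finally, let $A_j,B_j$ be i.i.d. with the interior variances. The transfer matrices
$$T_j=\begin{pmatrix}B_j^{-1}(E-A_j)&-B_j^{-1}\\ B_j^*&0\end{pmatrix}$$
send $(\psi_j,B_{j-1}^*\psi_{j-1})$ to $(\psi_{j+1},B_j^*\psi_j)$. Their Lyapunov exponents are $\pm\gamma_i$, where $0\le\gamma_1\le\dots\le\gamma_W$.

**Theorem 3 (Dorokhov's law).** For every $E\in(-2,2)$ and every fixed $k\ge1$,
$$\lim_{W\to\infty}W\gamma_k=\frac{3\,(1+\beta(k-1))}{\beta(4-E^2)}.$$

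Thus the localization length $W/\gamma_1$, measured in sites, is asymptotic to $\beta(4-E^2)W^2/3$. It doubles when time-reversal symmetry is broken.

### Method and scope

We condition $H$ to have a $k$-dimensional eigenspace at $E$. The profile then becomes a one-dimensional Gibbs field at inverse temperature of order $W$, weighted by a nonlocal determinant. We show that the energy is coercive and that the determinant varies slowly. Two integrations by parts then give the response to any linear tilt, and all three theorems follow.

Using the eigenfunction as a coordinate goes back to Kunz and Souillard [KS]; see [F] for Kac–Rice formulas for eigenvectors. The shift in Section 5 is in the spirit of the Mermin–Wagner arguments of [CPSS, D1].

The equality of the three interior variances is essential for identity (6) below. I do not treat other couplings, non-Gaussian entries, the ring, or eigenvalue correlations.

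### Conventions and tools

Constants $c,C$ depend only on $\beta$, $k$ and a compact set of energies in $(-2,2)$. Both $n$ and $W$ are assumed larger than such a constant. The symbol $o(1)$ refers to $W\to\infty$, uniformly in $n$. Besides the Kac–Rice formula, Gaussian concentration and Oseledets' theorem, we use two published estimates.

**(W)** [PSSS, Theorem 2]. Add independent normalized GOE or GUE diagonal blocks to a deterministic Hermitian matrix of size $m$ over $\mathbb F$. The expected number of eigenvalues in an interval $I$ is then at most $Cm|I|$.

**(H)** [J, Chapter 5]. A polynomial $P$ of degree at most $d$ in any number of Gaussian variables satisfies $\|P\|_q\le C_q^d\|P\|_1$ for $1\le q<\infty$.

## 2. An exact formula

Fix $k\ge1$ and put
$$p=\beta k,\qquad \kappa=1+\beta(k-1)/2.$$
The space $\mathbb H$ of Hermitian $k\times k$ matrices has real dimension $k\kappa$. Theorems 1 and 2 use only $k=1$.

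Let $H^-$ be the restriction of $H$ to the first $n-1$ blocks, and let
$$\Sigma=E+B_{n-1}^*\big[(H^--E)^{-1}\big]_{n-1,n-1}B_{n-1}.$$
For an orthonormal frame $O\in\mathbb F^{W\times k}$, let $\psi\in\mathbb F^{N\times k}$ solve $\psi_n=O$ and $((H-E)\psi)_j=0$ for $j<n$. The remaining component of $(H-E)\psi$ is $(A_n-\Sigma)O$. Define
$$w(\Sigma,O)=(\text{density of }A_nO\text{ at }\Sigma O)\cdot\mathbb E_{A_n}\big|\det(A_n-\Sigma)_{O^\perp}\big|^{p}.$$
The subscript denotes compression, and the density is taken on $\{X:O^*X\in\mathbb H\}$. Let $\mathbb Q$ be the probability measure on $(H^-,B_{n-1},O)$ proportional to $w\,d\mathbb P\,dO$, where $dO$ is Haar measure.

For $k=1$, the law of $\psi$ under $\mathbb Q$ is, up to normalization of $\psi$, the law $\mathbb P_{E,n}$. To see this, apply Kac–Rice to the zeros of $(E,O)\mapsto(A_n-\Sigma(E))O$, with $O$ taken modulo phase. The Jacobian is
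$$O^*\Sigma'(E)O\cdot|\det(A_n-\Sigma)_{O^\perp}|^\beta .$$
Its first factor equals $\|\psi\|^2$ and cancels the probability $\|\psi\|^{-2}$ of choosing $U=n$.

Almost surely every $\psi_j$ has rank $k$. Successive polar decompositions give
$$\psi_j=O_jr_j,\qquad r_n=\mathrm{Id},\qquad r_{j+1}=e^{x_j/2}r_j,$$
with orthonormal frames $O_j$ and $x_j\in\mathbb H$. Define $h_j$ by
$$\chi_j:=O_j^*B_jO_{j+1}=e^{x_j/4}h_je^{-x_j/4}.$$
We shall see that $h_j\in\mathbb H$. Our field is
$$y_j=\big(x_j,\ h_j-\tfrac E3\mathrm{Id}\big),\qquad 1\le j<n.$$

With $x_0=x_n=h_0=h_n=0$, put
$$S_j=\tfrac13(\mathrm{Id}+e^{x_j}+e^{-x_{j-1}}),\qquad \alpha_j=E-e^{x_j/4}h_je^{x_j/4}-e^{-x_{j-1}/4}h_{j-1}e^{-x_{j-1}/4},$$
$$L=\sum_{j=1}^n\log\det S_j,\qquad Q=\sum_{j=1}^n\frac{|\alpha_j|^2}{2s_{jj}}+3\sum_{j=1}^{n-1}|\chi_j|^2,\qquad \Phi=L+Q.$$
Define $2k\times2k$ matrices
$$\mathcal C_j=\frac13\begin{pmatrix}e^{x_j/2}&0\\0&e^{-x_{j-1}/2}\end{pmatrix}-\frac19\begin{pmatrix}-e^{3x_j/4}\\ e^{-3x_{j-1}/4}\end{pmatrix}S_j^{-1}\begin{pmatrix}-e^{3x_j/4}&e^{-3x_{j-1}/4}\end{pmatrix}.\tag{2}$$
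For $j=1$ keep only the upper left corner, and for $j=n$ only the lower right corner.

Let $H'$ be distributed as $H$ with $k$ coordinates removed from each block, and let
$$M=\begin{pmatrix}-\operatorname{diag}(h_1,\dots,h_{n-1})&V^*\\ V&H'-E\end{pmatrix},\qquad Z=\mathbb E|\det M|^p.$$
Call the first $n-1$ groups of $k$ coordinates $f_1,\dots,f_{n-1}$. In block $j$, the matrix $V$ vanishes outside the columns $(f_j,f_{j-1})$, where it equals $V_j=W^{-1/2}g_j\mathcal C_j^{1/2}$. The $g_j$ are standard Gaussian matrices over $\mathbb F$, independent of each other and of $H'$.

Let $\mathfrak j(x)=\prod(\sinh\Delta/\Delta)^\beta$, where $\Delta$ runs over the half-differences of the $\binom k2$ pairs of eigenvalues of $x$. For $\theta\in\mathbb R^{n-1}$, let $\mathbb P^\theta$ have density proportional to
$$F(y)=\exp\Big(-\frac{\beta W}2\Phi+\sum_j\theta_j\operatorname{Tr}x_j+R\Big),\qquad R=\log Z+\frac p2L+\sum_j\log\mathfrak j(x_j).\tag{3}$$

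**Proposition 4.** Under $\mathbb Q$, the field $y$ has law $\mathbb P^\theta$ with $\theta_j\equiv\kappa/2$.

*Proof.* Apply Kac–Rice to the affine map $(\psi_j)_{j<n}\mapsto((H-E)\psi)_{j<n}$, whose Jacobian is $|\det(H^--E)|^p$. By Schur's formula, $\mathbb Q$ is obtained by integrating over $\psi$, imposing $(H-E)\psi=0$ in the Gaussian density, and weighting by $|\det(H-E)_{\mathcal U}|^p$. Here $\mathcal U$ is the sum of the first $n-1$ blocks and $O_n^\perp$. We collect the factors.

*Volume.* The Wishart polar formula gives $d\psi_j=\text{const}\cdot|\det r_j|^{\beta W}\mathfrak j(x_j)\,dx_j\,dO_j$. Multiplying the $j$-th constraint on the right by $r_j^{-1}$ cancels $|\det r_j|^{\beta W}$.

By invariance we may take every $O_j$ to be the first $k$ coordinate vectors. Write
$$A_j=\begin{pmatrix}\alpha_j&a_j^*\\a_j&A_j'\end{pmatrix},\qquad B_j=\begin{pmatrix}\chi_j&c_{j+1}^*\\ b_j&B_j'\end{pmatrix}.$$
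The constraints become
$$\alpha_j-E+e^{x_j/4}h_je^{x_j/4}+e^{-x_{j-1}/4}h_{j-1}^*e^{-x_{j-1}/4}=0,\qquad a_j+b_je^{x_j/2}+c_je^{-x_{j-1}/2}=0,$$
with $b_n=c_1=0$. They do not involve $H'$.

*First constraints.* The substitution $\chi_j\to h_j$ has Jacobian one. The anti-Hermitian parts, for $j<n$, form a triangular system that forces $h_j=h_j^*$. Congruence by $e^{x/4}$ on anti-Hermitian matrices has determinant $e^{(p-\kappa)\operatorname{Tr}x/2}$. So these constraints contribute $\prod_je^{(\kappa-p)\operatorname{Tr}x_j/2}$. The Hermitian parts determine $\alpha_j$ and leave the Gaussian weight $e^{-\beta WQ/2}$.

*Second constraints.* Each of the $W-k$ rows has covariance $S_j/W$. They contribute $\prod_j(\det S_j)^{-\beta(W-k)/2}$. By Gaussian conditioning, the rows of $V_j:=(-b_je^{x_j/4},\,c_je^{-x_{j-1}/4})$ are then independent with covariance $\mathcal C_j/W$.

*Determinant.* In $\mathcal U$, replace the frames $O_j$, $j<n$, by
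$$f_j=(\psi_1,\dots,\psi_j,0,\dots,0)\,r_j^{-1}e^{-x_j/4}.$$
Then $(H-E)f_j$ has only two nonzero blocks: $-B_jO_{j+1}e^{x_j/4}$ in position $j$, and $B_j^*O_je^{-x_j/4}$ in position $j+1$. By Hermiticity, $f_i^*(H-E)f_j=-\delta_{ij}h_j$. Hence the form $H-E$ has matrix $M$ in the new basis. The change of basis is block triangular, so
$$|\det(H-E)_{\mathcal U}|^p=|\det M|^p\prod_je^{p\operatorname{Tr}x_j/2}.$$
The product of all these factors is (3). ∎

For $k=1$ we have $x_j=\log(\|\psi_{j+1}\|^2/\|\psi_j\|^2)$. Changing the value of $U$ from $n$ to $u$ multiplies the weight by $\|\psi_u\|^2/\|\psi_n\|^2$. Therefore
$$\mathbb P_{E,u}=\mathbb P^\theta\ \text{ with }\ \theta_j=\tfrac12-\mathbf 1_{j\ge u},\qquad \frac{\mathbb P_E(U=u')}{\mathbb P_E(U=u)}=\mathbb E_{E,u}\frac{\|\psi_{u'}\|^2}{\|\psi_u\|^2}.\tag{4}$$

We need two properties of $\mathcal C_j$. From (2) and the conditional Gaussian density of $(b_j,c_j)$,
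$$\|\mathcal C_j^{\pm1}\|\le Ce^{C(|x_{j-1}|+|x_j|)}.\tag{5}$$
Also, for $1<j<n$, if $x_{j-1}=x_j=t\,\mathrm{Id}$, then
$$\frac{d}{dt}\Big|_{t=0}S_j=0,\qquad \frac{d}{dt}\Big|_{t=0}\mathcal C_j=0.\tag{6}$$
The second identity holds because $\frac13\cdot\frac12=\frac19\cdot\frac32$. Thus a uniform slope does not change the covariance of $V$ to first order.

## 3. Coercivity

Put $\omega(y)=\min(|y|,|y|^2)$. Direct substitution gives $\Phi(0)=nkE^2/2$.

**Lemma 5.** $\Phi(y)-\Phi(0)\ge c\sum_j\omega(y_j)$.

*Proof.* **Step 1.** Concavity of $\log\det$, applied to $S_j=\frac23\cdot\frac{\mathrm{Id}+e^{x_j}}2+\frac13e^{-x_{j-1}}$, gives
$$\log\det S_j\ge\tfrac13\operatorname{Tr}(x_j-x_{j-1})+\tfrac23\operatorname{Tr}\log\cosh(x_j/2).$$
Summing, $L\ge c\sum_j\omega(x_j)$.

**Step 2.** We prove
$$Q\ge\Phi(0)-\tfrac14E^2L.\tag{7}$$
Let $\mathbf h$ be the Hermitian block tridiagonal matrix with blocks $\alpha_j,\chi_j$. Then $\mathbf hr=Er$ and $Q=\frac12\sum s_{ij}^{-1}|\mathbf h_{ij}|^2$, with sums over $|i-j|\le1$. For $G_j=\sum_is_{ji}r_i^*r_i$ we have $\det S_j=\det G_j/|\det r_j|^2$. After a unitary change of basis in each block, assume that every $r_j$ is upper triangular with positive diagonal.

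Fix $a\in\{1,\dots,k\}$ and put $d_j=(r_j)_{aa}$. Let $z_j$ minimize $z^*G_jz$ over $z\in e_a+\operatorname{span}(e_b:b<a)$, and write the minimum as $\sigma_jd_j^2$. By the Cholesky decomposition, the product of the $\sigma_j$ over $a$ is $\det S_j$. Triangularity gives
$$\sigma_jd_j^2=\sum_is_{ji}\Big(d_i^2+\sum_{b<a}|(r_iz_j)_b|^2\Big),\tag{8}$$
$$Ed_j=\sum_i\Big((\mathbf h_{ji})_{aa}d_i+\sum_{b<a}(\mathbf h_{ji})_{ab}(r_iz_j)_b\Big).$$
Multiply the last identity by $\mu_j/d_j$, where $\mu\in\mathbb R^n$, sum over $j$, and take real parts. After symmetrization, the coefficient of $\operatorname{Re}(\mathbf h_{ji})_{aa}$ is $\frac12(\mu_jd_i/d_j+\mu_id_j/d_i)$. Young's inequality and (8) give
$$E\langle\mathbf 1,\mu\rangle\le Q_a+\tfrac14\langle\mu,(\sigma+s)\mu\rangle,\qquad Q_a:=\sum_{i,j}s_{ji}^{-1}\Big(\tfrac12|(\mathbf h_{ji})_{aa}|^2+\sum_{b<a}|(\mathbf h_{ji})_{ab}|^2\Big),$$
where $\sigma=\operatorname{diag}(\sigma_j)$. Hermiticity gives $\sum_aQ_a=Q$.

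By (8) and Jensen's inequality, $s(d^{2t})\le\sigma^td^{2t}$ entrywise for $0\le t\le1$. The Schur test, together with $s_{jj}>0$, yields
$$0<\sigma^t+s\le2\sigma^t$$
as quadratic forms. Let $\phi(t)=\langle\mathbf 1,(\sigma^t+s)^{-1}\mathbf 1\rangle$. Optimizing over $\mu$ gives $Q_a\ge E^2\phi(1)$. With $\mu_t=(\sigma^t+s)^{-1}\mathbf 1$ and $l=\log\sigma$,
$$\phi''(t)=2\langle l\sigma^t\mu_t,(\sigma^t+s)^{-1}l\sigma^t\mu_t\rangle-\langle\mu_t,l^2\sigma^t\mu_t\rangle\ge0.$$
Since $\mu_0=\frac12\mathbf 1$, we obtain $\phi(1)\ge\phi(0)+\phi'(0)=\frac n2-\frac14\sum_j\log\sigma_j$. Summing over $a$ proves (7).

**Step 3.** We now have $\Phi-\Phi(0)\ge(1-E^2/4)L$. In particular, $0$ is a critical point of $\Phi$ and of $L$, hence of $Q$.

Put $\tilde h_j=\frac E3\mathbf 1_{|x_j|\le1}\mathrm{Id}$. The expression for $Q(x,\tilde h)$ involves only those $x_j$ with $|x_j|\le1$. Taylor's formula therefore gives $Q(x,\tilde h)\le\Phi(0)+CL$.

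The function $Q$ is quadratic in $h$, and $|\chi_j|\ge|h_j|$, as one sees in an eigenbasis of $x_j$. Using (7) at the midpoint,
$$\tfrac32\sum_j|h_j-\tilde h_j|^2\le Q(x,h)+Q(x,\tilde h)-2Q\big(x,\tfrac{h+\tilde h}2\big)\le C(\Phi-\Phi(0)).$$
Since $\sum_j|\tilde h_j-\frac E3\mathrm{Id}|^2\le CL$, the lemma follows. ∎

## 4. The determinant varies slowly

In this section $\mathcal C_j>0$ and $h_j\in\mathbb H$ are arbitrary independent parameters. All bounds are uniform in them.

**Proposition 6.** There is $\epsilon_W\to0$ such that, for every $j$,
$$|\partial_{\mathcal C_j}\log Z\,[\dot{\mathcal C}]|\le\epsilon_W\sqrt W\,\|\mathcal C_j^{-1/2}\dot{\mathcal C}\mathcal C_j^{-1/2}\|,\qquad |\partial_{h_j}\log Z\,[\dot h]|\le\epsilon_W\sqrt W\,\|\mathcal C_j^{-1}\|\,\|\dot h\|.$$

Consider a principal submatrix of $M$ made of whole groups of coordinates, which contains block $i$ whenever it contains $f_i$. It is almost surely invertible, because its determinant is a nonzero polynomial. To check this, take $H'-E$ to be a generic scalar, and let the only nonzero entries of $V$ be an orthonormal frame in column $f_i$ and block $i$, for each $i$. In particular $Z>0$, and the Schur complements below exist.

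Fix $j$. Let $M^\circ$ be $M$ with $f_{j-1},f_j$ deleted, and let $K$ be the $(j,j)$ block of $(M^\circ)^{-1}$. Note that $M^\circ$ does not involve $g_j$.

Fix an integer $\ell$ with $(\ell-2)(2-|E|)>3$ on our compact set of energies, and assume $n\ge2\ell+1$. Let $\Lambda=[j-\ell,j+\ell]\cap[1,n]$, and let $H'_\Lambda$ be the restriction of $H'$ to these blocks.

**Lemma 7.** There are $c,C,t_0>0$ with the following property. Fix $t\in(0,t_0]$ and let $W\ge W_0(t)$. Conditionally on all variables except $H'_\Lambda$, with probability at least $1-e^{-c(t)W^2}$, the number of eigenvalues of $K^{-1}$ in $[-t,t)$ lies between $ctW$ and $CtW$.

*Proof.* **Reduction to the box.** Let $\nu$ count negative eigenvalues, and let $\Pi_i$ project onto block $i$. Inertia is additive under Schur complements, so the number in question is $\nu(M^\circ-t\Pi_j)-\nu(M^\circ+t\Pi_j)$.

Delete every $f_i$ with $\{i,i+1\}\cap\Lambda\ne\emptyset$. By interlacing, this changes the number by $O(1)$. Then take the Schur complement onto $\Lambda$. Up to $O(1)$, the number is
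$$\nu(\mathcal H_t)-\nu(\mathcal H_{-t}),\qquad \mathcal H_t=H'_\Lambda+\Gamma-E-t\Pi_j.$$
Here $\Gamma$ is Hermitian, fixed by the conditioning, and supported on the blocks with $|i-j|=\ell$.

**Positivity of the density.** For $\eta>0$ set $m_i=W^{-1}\mathbb E\operatorname{Tr}\Pi_i(\mathcal H_t-\mathrm i\eta)^{-1}$. By (W), $\operatorname{Im}m_j\le C$. We claim that there are $c,t_0>0$ such that, for each $\eta\in(0,t_0]$ and $W\ge W_0(\eta)$,
$$\operatorname{Im}m_j\ge c\qquad\text{for all }|t|\le t_0\text{ and all }\Gamma.\tag{9}$$

Gaussian integration by parts and the Poincaré inequality give, uniformly in $\Gamma$,
$$1+\big(E+\mathrm i\eta+t\delta_{ij}+(sm)_i\big)m_i=O_\eta(W^{-1}),\qquad |i-j|<\ell.$$
Any subsequential limit as $W\to\infty$ solves these equations exactly. It therefore satisfies
$$\operatorname{Im}m_i=|m_i|^2\big(\eta+(s\operatorname{Im}m)_i\big)>0.$$
Adding this identity at two neighbouring sites of the range $|i-j|<\ell$ gives
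$$|m_i|^2+|m_{i+1}|^2\le3.\tag{10}$$

Suppose (9) fails. By (10) we can take a further limit with $\eta,t,\operatorname{Im}m_j\to0$. The limiting equations hold for $|i-j|<\ell-1$, and there $m_i\ne0$. Their imaginary parts propagate $\operatorname{Im}m_i=0$ from $j$ to all $|i-j|<\ell$. So on some run of $\ell-2$ consecutive sites we have a real solution of
$$-1/m_i=E+\tfrac13(m_{i-1}+m_i+m_{i+1}).$$
Changing signs if necessary, assume $E\ge0$.

If $m_i>0$ at a site of the run, then $|m_{i-1}|+|m_{i+1}|\ge3/m_i+m_i\ge2\sqrt3$. This contradicts (10). Hence $m_i<0$ on the run. Summing the equations and using (10) for the end terms,
$$(\ell-2)E\ge\sum_i\big(|m_i|^{-1}+|m_i|\big)-3\ge2(\ell-2)-3.$$
This contradicts the choice of $\ell$, and proves (9).

**Concentration.** Let $\varphi(\xi)=\frac12-\frac1\pi\arctan(\xi/\eta)$. Then
$$|\mathbf 1_{\xi<0}-\varphi(\xi)|\le\varphi_1(\xi):=\min(1,\eta/|\xi|).$$
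By (W), $\mathbb E\operatorname{Tr}\varphi_1(\mathcal H_{\pm t})\le CW\sqrt\eta$. Also,
$$\frac d{dt}\mathbb E\operatorname{Tr}\varphi(\mathcal H_t)=\frac W\pi\operatorname{Im}m_j\in[cW,CW].$$
Choose $\sqrt\eta$ to be a small multiple of $t$. The traces of $\varphi(\mathcal H_{\pm t})$ and $\varphi_1(\mathcal H_{\pm t})$ are $C/\eta$-Lipschitz functions of the underlying standard Gaussians. A deviation by a small multiple of $tW$ therefore has probability at most $2e^{-ct^2\eta^2W^2}$. ∎

*Proof of Proposition 6.* Fix a small $\epsilon>0$. Let $\mathcal G$ be the event that the conclusion of Lemma 7 holds for $t=\epsilon^2$ and for $t=\epsilon^6$. It does not depend on $g=g_j$. On $\mathcal G$:

- at most $C\epsilon^2W$ singular values of $K$ exceed $\epsilon^{-2}$;
- at least $c\epsilon^6W$ singular values of $K$ are at least $\epsilon^{-6}$.

First fix all variables except $g$. Then $P(g)=\det M$ is a real polynomial of degree at most $4k$. We have $P=\det M^\circ\cdot\det\Xi$, where the Schur complement $\Xi$ has size at most $2k$ and
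$$\Xi=-W^{-1}\mathcal C_j^{1/2}g^*Kg\,\mathcal C_j^{1/2}+(\text{terms affine in }g).$$
By the chain rule, the real Hessian $\nabla^2P$ differs by an operator of rank at most $4k^2$ from
$$X\mapsto-\frac2WKX\Omega,\qquad \Omega=\det M^\circ\cdot\mathcal C_j^{1/2}\operatorname{adj}(\Xi)\,\mathcal C_j^{1/2}.$$
The singular values of this last operator are $2/W$ times the products of those of $K$ and $\Omega$.

On $\mathcal G$, for large $W$, interlacing gives
$$|\nabla^2P|\ge c\,\epsilon^{-3}W^{-1/2}\|\Omega\|.\tag{11}$$
Moreover, at most $C\epsilon^2W$ singular values of $\nabla^2P$ exceed $2\epsilon^{-2}\|\Omega\|/W$. Applying Cauchy–Schwarz to these, we bound the trace norm:
$$\|\nabla^2P\|_{\rm tr}\le C\epsilon\sqrt W|\nabla^2P|+C\epsilon^{-2}\|\Omega\|\le C\epsilon\sqrt W|\nabla^2P|.\tag{12}$$
The Hermite expansion gives $\mathbb E_g|\nabla^2P|^2\le C\,\mathbb E_gP^2$.

Let $\dot P$ be the derivative of $P$ in the parameter. Normalize the variation so that the norm factor in the proposition is one.

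For a variation of $h_j$, we have $|\dot P|\le C\|\Omega\|$, which (11) controls.

A variation of $\mathcal C_j$ is realized by $g\mapsto ge^{t\Theta}$, with $\Theta=\frac12\mathcal C_j^{-1/2}\dot{\mathcal C}\mathcal C_j^{-1/2}$. In standard real Gaussian coordinates, $\dot P=\sum T_{ab}g_b\partial_aP$ with $\|T\|\le1$. Multiplication by $g_b$ equals $\partial_b^*+\partial_b$, so
$$\dot P=\sum_{a,b}T_{ab}\partial_b^*\partial_aP+\operatorname{Tr}(T\nabla^2P).$$
The first operator preserves the $m$-th Hermite space and has norm at most $m$ there. The second term is controlled by (12).

In both cases, $\|\dot P\|_{L^2(g)}\le C\epsilon\sqrt W\|P\|_{L^2(g)}$ on $\mathcal G$. By (H), the same holds in $L^p(g)$. Integrating over the other variables,
$$\mathbb E\,\mathbf 1_{\mathcal G}|\dot P|^p\le(C\epsilon\sqrt W)^pZ.$$

Next fix all variables except $H'_\Lambda$. In these entries, $\dot P$ has degree at most $(2\ell+1)W$. Lemma 7, Cauchy–Schwarz and (H), applied conditionally, give
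$$\mathbb E\,\mathbf 1_{\mathcal G^c}|\dot P|^p\le e^{-c(\epsilon)W^2}C^W\,\mathbb E|\dot P|^p\le\tfrac12\mathbb E|\dot P|^p.$$
Thus $\|\dot P\|_p\le C\epsilon\sqrt W\|P\|_p$. Hölder's inequality gives $|\dot Z|\le p\|P\|_p^{p-1}\|\dot P\|_p\le C\epsilon\sqrt WZ$. Since $\epsilon$ was arbitrary, the proof is complete. ∎

## 5. Linear response

Throughout this section $\|\theta\|_\infty\le2\sqrt W$.

**Lemma 8.** $\mathbb E^\theta e^{\sqrt W|y_j|}\le C$ for every $j$.

*Proof.* Let $\rho$ be a large constant and let $W\ge\rho^2$. Call an index $i$ *good* if $\sqrt W|y_i|\le\rho$, and *bad* otherwise. Let $I$ be an interval of indices whose outside neighbours, if any, are good. Let $y^\circ$ be $y$ with the coordinates in $I$ set to zero. We claim, with $c,C$ independent of $\rho$, that
$$\frac{F(y)}{F(y^\circ)}\le e^{C\rho^2}\prod_{i\in I}e^{-cW\omega(y_i)+C\sqrt W|y_i|},\tag{13}$$
$$\frac{F(y)}{F(y^\circ)}\ge e^{-C\rho^2-C|I|}\qquad\text{if }\sqrt W|y_i|\le1\text{ for all }i\in I.\tag{14}$$

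The energy $\Phi$ has only nearest-neighbour interactions. To compute $\Phi(y)-\Phi(y^\circ)$, we may therefore set to zero all coordinates outside $I$ and its neighbours. Lemma 5 and Taylor's formula at the critical point $0$ then give the required bounds for $\Phi$.

It remains to show $|R(y)-R(y^\circ)|\le C\sqrt W\sum_{i\in I}|y_i|$. For the terms other than $\log Z$, this follows from smoothness and linear growth. For $\log Z$, put
$$\Theta_i=\log\big(\mathcal C_i(y^\circ)^{-1/2}\,\mathcal C_i(y)\,\mathcal C_i(y^\circ)^{-1/2}\big).$$
Smoothness and (5) give $\sum_i\|\Theta_i\|\le C\sum_{i\in I}|x_i|$. Integrate Proposition 6 along the paths $\mathcal C_i(y^\circ)^{1/2}e^{t\Theta_i}\mathcal C_i(y^\circ)^{1/2}$, from $t=1$ to $t=0$. Then move the $h_i$, $i\in I$, along line segments; the relevant $\mathcal C_i^{-1}$ are now bounded. This proves (13) and (14). Taking $I$ to be all indices also shows that $F$ is integrable.

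Now condition on the coordinates outside $I$ and put $\xi_i=\sqrt Wy_i$. For bad $i$ we have $W\omega(y_i)\ge\rho|\xi_i|$. Use (14) to bound the conditional normalization from below. The contribution to $\mathbb E^\theta e^{|\xi_j|}$ from the event that $I\ni j$ is a maximal bad interval is then at most
$$e^{C\rho^2}\Big(C\int_{|\xi|>\rho}e^{-(c\rho-C)|\xi|}\,d\xi\Big)^{|I|}.$$
Choose $\rho$ so that the bracket is below $\frac12$, and sum over $I\ni j$. The event that $j$ is good contributes at most $e^\rho$. ∎

**Proposition 9.** For every interval $I\subset\{1,\dots,n-1\}$,
$$\Big|\mathbb E^\theta\sum_{j\in I}\operatorname{Tr}x_j-\frac{kv}W\sum_{j\in I}\theta_j\Big|\le\frac{C\delta|I|}W+\frac C{\sqrt W},\qquad \delta=\epsilon_W+\frac{1+\|\theta\|_\infty}{\sqrt W}.$$

*Proof.* Put $\hat y_j=|y_{j-1}|+|y_j|+|y_{j+1}|$, omitting missing terms. By Lemma 8, Proposition 6 and (5),
$$\mathbb E^\theta\,\hat y_j^{\,q}e^{C\hat y_j}\le C_qW^{-q/2}\quad(q\ge0),\qquad |\nabla_jR|\le C\delta\sqrt We^{C\hat y_j}.\tag{15}$$
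Derivatives of $\Phi$ at index $j$, of any fixed positive order, are bounded by $Ce^{C\hat y_j}$. These bounds justify the integrations by parts and control the Taylor remainders below.

**Step 1: second moments.** Let $\mathcal A=\nabla^2\Phi(0)$. It is block tridiagonal, and $c\le\mathcal A\le C$ by Lemma 5. Integration by parts gives $-\mathbb E^\theta[\nabla_j\log F\otimes y_i]=\delta_{ij}\mathrm{Id}$. Hence, by (15),
$$\tfrac{\beta W}2\,\mathbb E^\theta[(\mathcal Ay)_j\otimes y_i]=\delta_{ij}\mathrm{Id}+O(\delta).$$

Apart from two boundary terms, $\Phi$ is a sum of translates of
$$\phi(y_{j-1},y_j)=\log\det S_j+\tfrac32\big(|\alpha_j|^2+|\chi_{j-1}|^2+|\chi_j|^2\big).$$
Let $\mathcal A_\infty$ be the corresponding Hessian on $\mathbb Z$. It also satisfies $c\le\mathcal A_\infty\le C$. The Neumann series in $1-\mathcal A/C$ shows that the entries of $\mathcal A^{-1}$ decay exponentially, and are exponentially close to those of $\mathcal A_\infty^{-1}$ away from the ends. Thus
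$$\tfrac{\beta W}2\,\mathbb E^\theta[y_j\otimes y_i]=(\mathcal A_\infty^{-1})_{ji}+O\big(\delta+e^{-c\min(j,n-j)}\big).\tag{16}$$

Let $y^\dagger$ denote $y$ with the sign of its $x$-component reversed. Then $\phi(y,y')=\phi(y'^\dagger,y^\dagger)$. So $\mathcal A_\infty$ is invariant under each reflection $y_{j+i}\mapsto y_{j-i}^\dagger$.

**Step 2: a shift of the slope.** Let $\partial_j$ be the derivative along $x_j\mapsto x_j+t\,\mathrm{Id}$, and put $\mathcal D=\sum_{j\in I}\partial_j$. Integration by parts gives
$$\tfrac{\beta W}2\,\mathbb E^\theta\mathcal D\Phi=k\sum_{j\in I}\theta_j+\mathbb E^\theta\mathcal DR.\tag{17}$$

The function $\mathfrak j$ is invariant under scalar shifts. If $i-1,i\in I$, then (6) gives
$$\|\mathcal D\mathcal C_i\|+\|\mathcal DS_i\|\le C\hat y_ie^{C\hat y_i}.$$
Only two other indices $i$ are affected by $\mathcal D$. Proposition 6 and (15) therefore give
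$$\mathbb E^\theta|\mathcal DR|\le C\delta|I|+C\sqrt W.$$

Next expand $\partial_j\Phi$ at $0$ into a linear part, a quadratic part $q_j$, and a remainder. The remainder has mean $O(W^{-3/2})$.

For $2\le j\le n-2$, the function $\partial_j\Phi$ is odd under reflection about $j$, and so is $q_j$. Its contraction with the reflection-invariant matrix $\mathcal A_\infty^{-1}$ vanishes. By (16),
$$W\sum_{j\in I}|\mathbb E^\theta q_j|\le C\delta|I|+C.$$

For the linear parts, apply $\mathcal A_\infty$ to the constant sequence $(\mathrm{Id},0)$. By translation and conjugation invariance, the result is a constant sequence $(a\,\mathrm{Id},a'\,\mathrm{Id})$. Reflection forces $a'=0$, and
$$a=\frac{d^2}{dt^2}\Big|_{t=0}\Big[\log\frac{1+2\cosh t}3+\frac32\Big(E-\frac{2E}3\cosh\frac t2\Big)^2\Big]=\frac{4-E^2}6.$$
So the linear parts sum to $a\sum_{j\in I}\operatorname{Tr}x_j$, up to a bounded number of terms at the ends of $I$. Each such term has mean $O(W^{-1/2})$.

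Insert these estimates in (17) and use $\beta a/2=1/v$. ∎

## 6. Proofs of Theorems 1 and 2

Take $k=1$, let $\theta$ be as in (4), and put $X_j=\log\|\psi_j\|^2$. For any $g\in\mathbb R^{n-1}$,
$$\log\mathbb E^\theta e^{\sum_j g_jx_j}=\int_0^1\mathbb E^{\theta+tg}\sum_jg_jx_j\,dt.\tag{18}$$
Suppose $g$ is a combination, with bounded coefficients, of a bounded number of indicators of intervals. Proposition 9 then gives
$$\log\mathbb E^\theta e^{\sum_j g_jx_j}=\frac vW\sum_j\Big(\theta_jg_j+\frac{g_j^2}2\Big)+o(1)\Big(1+\frac{|\operatorname{supp}g|}W\Big).\tag{19}$$
This proves **Theorem 2(b)**.

**Proof of Theorem 2(a).** Formula (19) gives convergence of the finite-dimensional distributions of $Y_W$ to those of (1).

For tightness, let $|I|\le W$ and take $g=\pm\sqrt{W/|I|}\,\mathbf 1_I$. By Proposition 9, the right side of (18) is at most $C$. Hence
$$\mathbb E_{E,u}|X_i-X_j|^4\le C(|i-j|/W)^2,\qquad |i-j|\le W,\tag{20}$$
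and Kolmogorov's criterion applies.

It remains to control the tails of the normalization
$$(W\|\psi_u\|^2)^{-1}=W^{-1}\sum_je^{X_j-X_u}.$$
Let $J_m$ consist of the sites on one side of $u$ at distance in $[mW,(m+1)W)$, and let $j_0$ be its site nearest to $u$. By Cauchy–Schwarz, Jensen's inequality and (19),
$$\mathbb E\Big(\frac1W\sum_{j\in J_m}e^{X_j-X_u}\Big)^{1/4}\le\big(\mathbb Ee^{(X_{j_0}-X_u)/2}\big)^{1/2}\Big(\frac1W\sum_{j\in J_m}\mathbb Ee^{X_j-X_{j_0}}\Big)^{1/4}\le Ce^{-cm}.$$
So the tails are uniformly small in probability. The normalization converges to $\int_{\mathcal J}e^Y$, jointly with $Y_W$. ∎

**Proof of Theorem 1.** The block $U$ is exactly uniform, and $\mathbb E[\lambda^m\mid U=u]=W^{-1}\mathbb E\operatorname{Tr}\Pi_uH^m$. The rows of $s$ sum to one, so Wick's formula shows that this is the $m$-th semicircle moment up to $O_m(W^{-1})$, uniformly in $u$ and $n$. Thus $(\lambda,U/n)\Rightarrow(\mathsf E,\mathsf U)$.

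Theorem 2(a) holds along every sequence with $E$ converging in $(-2,2)$ and $u/n$ converging in $(0,1)$. Integrating the conditional laws gives the stated limit.

If $n/W\to0$, then (20) and Kolmogorov's chaining bound give $\max_{i,j}|X_i-X_j|\to0$ in probability, uniformly under the laws $\mathbb P_{E,u}$. This proves the last assertion. ∎

**Proof of Theorem 2(c).** Since the block directions are uniform,
$$\mathbb E_E\sum_x|\psi(x)|^4=\frac{1+2/\beta}{W+2/\beta}\,\mathbb E_E\|\psi_U\|^2.$$
We must show that $\mathbb E_E\|\psi_U\|^2\sim1/n+v/(6W)$. By passing to subsequences, assume $n/W\to\tau\in[0,\infty]$.

Let $J\ni u$ be an interval of $\min(n,W)$ sites. The arithmetic–harmonic mean inequality gives
$$|J|\,\|\psi_u\|^2\le|J|^{-1}\sum_{j\in J}e^{X_u-X_j}.$$
The right side is bounded in $L^2$ by (19), so expectations pass to the limit. This settles $\tau=0$.

By (4) and Theorem 2(b) with $q=1$, the function $u\mapsto\mathbb P_E(U=u)$ is constant up to a factor $1+o(1)$ on intervals of length $O(W)$. So $U/n$ is asymptotically uniform if $\tau<\infty$. If $\tau=\infty$, then $\min(U,n-U)/W\to\infty$ in probability. It therefore suffices to prove, for finite $\tau$,
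$$\int_0^\tau\mathbb E\Big[\Big(\int_{-u}^{\tau-u}e^{Y}\Big)^{-1}\Big]du=1+\frac{v\tau}6.\tag{21}$$
The case $\tau=\infty$ follows by dividing by $\tau$ and using dominated convergence.

By scaling take $v=1$. By time reversal, the inner integral has the law of $\zeta_u+\zeta'_{\tau-u}$. Here $\zeta,\zeta'$ are independent diffusions started at $0$, with generator $\mathcal L_a=\partial_a+\frac12a^2\partial_a^2$. Put
$$z=\frac a{a+b},\qquad G(a,b)=z+(a+b)\Big(\frac{z^2}2-\frac{z^3}3-\frac z6\Big).$$
Differentiation gives
$$(\mathcal L_a-\mathcal L_b)G=\frac1{a+b}-\frac16,\qquad G(a,0)=1,\qquad G(0,b)=0.$$
At positive times $\zeta$ has finite moments of all positive and negative orders. Integrating $\frac d{du}\mathbb E\,G(\zeta_u,\zeta'_{\tau-u})$ over $(0,\tau)$ proves (21). ∎

## 7. Proof of Theorem 3

Fix $k$ and a large $W$, and let $n\to\infty$. With $\psi$ as in Section 2, put
$$\mathcal X_n=-\frac1n\log\det\psi_1^*\psi_1=\frac1n\sum_{j<n}\operatorname{Tr}x_j.$$

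**Step 1: the limit under $\mathbb P\otimes dO$.** We show that $\mathcal X_n\to2(\gamma_1+\dots+\gamma_k)$ in probability.

The matrix $[(H^--E)^{-1}]_{n-1,n-1}$ is the inverse of $A_{n-1}$ plus an independent Hermitian matrix. By (W), $\Sigma$ is tight as $n\to\infty$.

Let $\Psi_j$ be the $W\times W$ solution of the eigenvalue recursion with $\Psi_1=\mathrm{Id}$. Then
$$T_{n-1}\cdots T_1\binom{\mathrm{Id}}0=\binom{\mathrm{Id}}{E-\Sigma}\Psi_n,\qquad \psi_1=\Psi_n^{-1}O.\tag{22}$$
The range of $T_1\binom{\mathrm{Id}}0$ is the graph $\{(Xz,z)\}$ of $X=B_1^{-1}(E-A_1)(B_1^*)^{-1}$. This matrix has a density on the Hermitian matrices and is independent of $T_2,T_3,\dots$.

Fix $m\le W$. By Oseledets' theorem, the $m$-vectors growing under $T_n\cdots T_2$ at a rate below $\gamma_W+\dots+\gamma_{W-m+1}$ form a proper linear subspace. The $T_j$ preserve the standard skew-Hermitian form, so the top $m$ singular vectors of any product can be chosen to span an isotropic plane. Hence the slow subspace does not contain all decomposable isotropic $m$-vectors.

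Graphs of Hermitian matrices are dense among maximal isotropic subspaces. So the set of $X$ whose graph contains only slow $m$-vectors is a proper algebraic set, and has probability zero.

It follows that the singular values of the matrix on the left of (22) are $e^{n(\gamma_i+o(1))}$, $1\le i\le W$. By tightness of $\Sigma$, the same holds in probability for $\Psi_n$. Since $O$ is independent and Haar distributed, the logarithm of $\|\wedge^k(\Psi_n^{-1}O)\|/\|\wedge^k\Psi_n^{-1}\|$ is tight. This proves the claim.

**Step 2: the same limit under $\mathbb Q$.** We first show that
$$\int w(\Sigma,O)\,dO\le C_W\qquad\text{for all }\Sigma.$$
The Grassmannian is covered by finitely many charts in which, after permuting coordinates, the span of $O$ is that of $\binom{\mathrm{Id}}T$ with $|T_{ab}|\le1$. In such a chart, $(A_n-\Sigma)O=0$ means
$$A_n-\Sigma=\begin{pmatrix}T^*DT&-T^*D\\-DT&D\end{pmatrix}.$$
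The matrix $D$ is congruent to $(A_n-\Sigma)_{O^\perp}$ through a matrix that is bounded together with its inverse. So the chart contributes at most $C_W$ times the integral of the density of $A_n$ against
$$|\det D|^{\beta k}\,dT\,dD=d(DT)\,dD.$$
Bound the density of the upper left corner by its supremum. The densities of the other entries integrate to at most one, which gives the bound.

The function $w$ is positive and continuous, and $\Sigma$ is tight. Hence the normalizing constant of $\mathbb Q$ is bounded below uniformly in $n$. For any event $\mathcal E$ and any $\rho>0$,
$$\mathbb Q(\mathcal E)\le C_W\,\mathbb P(\|\Sigma\|>\rho)+C_{W,\rho}\,(\mathbb P\otimes dO)(\mathcal E).$$
So the convergence in Step 1 also holds under $\mathbb Q$.

**Step 3: the mean.** By Proposition 4 and Lemma 8, $\mathcal X_n$ is bounded in $L^2(\mathbb Q)$. Its mean therefore converges to $2(\gamma_1+\dots+\gamma_k)$. Proposition 9 with $\theta\equiv\kappa/2$ and $I=\{1,\dots,n-1\}$ gives, on letting $n\to\infty$,
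$$\gamma_1+\dots+\gamma_k=\frac{k\kappa v+o(1)}{4W},\qquad k\kappa=k+\frac{\beta k(k-1)}2.$$
Subtracting the same formula for $k-1$ yields $W\gamma_k\to(1+\beta(k-1))\,v/4$. This is the asserted limit. ∎
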